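# A nonamenable group with C\*(Γ) = ℂ ⊕ C\*ᵣ(Γ), and the weak containment problem for Fell bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite exact Kazhdan group Γ whose full C\*-algebra is the direct sum of ℂ and its reduced C\*-algebra. The group also carries a 2-cocycle whose full and reduced twisted C\*-algebras coincide. Thus weak containment does not imply amenability for Fell bundles or actions of discrete groups, a nonamenable group can have no exotic C\*-completion, and a nonamenable group can have an exact full C\*-algebra.

## 1. Introduction

Kaliszewski, Muhly, Quigg and Williams [KMQW] proved that the dual coaction on the full C\*-algebra $C^*(G,\mathscr A)$ of a Fell bundle is maximal. For discrete $G$, its normalization is the reduced algebra $C^*_r(G,\mathscr A)$. We answer three questions about the difference between full and reduced algebras of discrete groups.

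**Does weak containment imply amenability?** Exel [Ex] showed that his approximation property implies $C^*(G,\mathscr A)=C^*_r(G,\mathscr A)$. Buss and Ferraro [BF] record the converse as a major open problem. The converse holds for exact groups acting on commutative C\*-algebras [Ma, BEW], and its analogue holds for coarse groupoids [FLZ]. It fails for an étale groupoid [Wi] and for an action of the connected group $\mathrm{PSL}_2(\mathbb C)$ on the compact operators [BEW]. To our knowledge, no counterexample over a discrete group was known.

**Does every nonamenable group have an exotic C\*-algebra?** This means a completion strictly between $C^*(G)$ and $C^*_r(G)$. They exist for free groups [BG, Ok], for certain groups without free subgroups [GM], and for all nonamenable groups without property (T) [EQ, Remark 2.2]. The only way for a nonamenable group to have none is for $1\oplus\lambda$ to be faithful on $C^*(G)$. Kaliszewski, Landstad and Quigg [KLQ, §3] write that this "would be quite bizarre" and that they know no discrete example.

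**Does exactness of $C^*(G)$ imply amenability?** Kirchberg proved this for groups with the factorization property, including residually finite groups; see [Ki, BO].

One group answers all three questions negatively.

**Theorem A.** *There are an infinite, finitely generated, torsion-free, exact group $\Gamma$ with property (T) and a 2-cocycle $\sigma:\Gamma\times\Gamma\to\{\pm1\}$ such that:*

1. *$1\oplus\lambda:C^*(\Gamma)\to\mathbb C\oplus C^*_r(\Gamma)$ is an isomorphism;*
2. *$C^*(\Gamma,\sigma)\to C^*_r(\Gamma,\sigma)$ is an isomorphism;*
3. *$C^*_r(\Gamma)$ and $C^*_r(\Gamma,\sigma)$ are simple.*

**Corollary B.** *The nonamenable group $\Gamma$ has the following properties.*

- *$C^*(\Gamma)$ is exact.*
- *$\Gamma$ has no exotic group C\*-algebra. Every nontrivial irreducible unitary representation is weakly equivalent to the regular representation.*
- *Some Fell line bundle over $\Gamma$ has equal full and reduced C\*-algebras but fails the approximation property. Its dual coaction is both maximal and normal.*
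- *$\Gamma$ has nonamenable actions on $\mathcal K(\ell^2\Gamma)$ and on $\mathcal O_2$ whose full and reduced crossed products coincide.*

*Proof.* The first two statements are immediate. For the third, take the line bundle defined by $\sigma$. Its approximation property would give almost invariant vectors in $\ell^2\Gamma$.

For the last, $C^*_r(\Gamma,\sigma)$ is exact, so it embeds unitally in $\mathcal O_2$ [KP]. Thus, for $A=\mathcal K$ or $\mathcal O_2$, there is a $\sigma$-representation $u$ in $M(A)$. The two crossed products by $\operatorname{Ad}u$ are canonically $A\otimes C^*(\Gamma,\sigma)$ and $A\otimes C^*_r(\Gamma,\sigma)$. The action is trivial on the centre of $A^{**}$, so it is not amenable. ∎

**The idea.** Place $n$ group elements on the edges of complete graphs with $D$ vertices, and impose the relations read around triangles. The labels then have the form $h_i^{-1}h_j$. Positivity of $(\sum\pm h_i)^*(\sum\pm h_i)$ bounds the real part of a prescribed balanced signed sum of the labels by $O(n/D)$, in every unitary representation. For a random arrangement, we show that $D$ can be almost $\sqrt n$ without collapsing the group. This forces almost the same cancellation as in the regular representation. We then iterate, preserving exactness.

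The geometry builds on Gromov's random graphical quotients [Gr], Ollivier's method of ordering relators by multiplicity [Ol1], and Olshanskii's minimal cut systems [Os]. Section 3 is a variant of Ancona's inequality. Lemma 6 borrows the idea of closure under rigid extensions from [SS].

## 2. Standard facts

Write $B(r)$ for a word ball about the identity and $B(x,r)=xB(r)$.

**(F1)** [BH, III.H and III.Γ] In a $\delta$-hyperbolic Cayley graph, geodesic triangles are uniformly close to tripods. A path joining the ends of a geodesic and avoiding the $r$-ball about one of its points has length at least $2^{(r-1)/\delta}$. A loop of length $l$ decomposes into at most $l$ loops of length bounded in terms of $\delta$. The Rips complex is contractible once its parameter is large in terms of $\delta$.

**(F2)** Let $G$ be torsion-free, nonelementary and hyperbolic, with growth rate $q$. Balls and spheres of radius $r$ have size comparable to $q^r$ [Co]. Centralizers of nontrivial elements are cyclic, and translation lengths of nontrivial elements are bounded below [BH, III.Γ.3]. Hence, uniformly in $h,h'\ne1$, the equation $x^{-1}hx=h'$ has $O(r)$ solutions in $B(r)$.

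Such a group also has Powers' averaging property [dlH]: an element of $\mathbb C[G]$ with zero coefficient at $1$ has convex combinations of conjugates of arbitrarily small reduced norm.

**(F3)** (Gromov–Papasoglu [Pa]; see [Ol1, Appendix A].) For every $C$ there are $K,C'$ with the following property. Suppose a finite presentation has relators of length at most three, and $\operatorname{Area}(y)\le C|y|$ for all null words of area at most $K$. Then $\operatorname{Area}(y)\le C'|y|$ for all null words. Consequently the Cayley graph is hyperbolic, with a constant depending only on $C$.

**(F4)** There is an infinite hyperbolic group with property (T) and a finite aspherical presentation complex. Random groups at densities in $(1/3,1/2)$ are examples, by results of Gromov, Ollivier and Żuk; see [Ol2, KK].

**(F5)** Fix a finite generating set $S_0$ of $G$. An *$(R,\varepsilon)$-witness* is a family of probability measures $(\xi_x)_{x\in G}$ on $G$ with $\operatorname{supp}\xi_x\subset B(x,R)$ and $\|\xi_x-\xi_{xs}\|_1\le\varepsilon$ for $s\in S_0$. The group is exact if and only if, for every $\varepsilon>0$, it has such a witness for some $R$. Hyperbolic groups are exact [BO, Chapter 5]. Witnesses in quotients always refer to the image of $S_0$.

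## 3. A word metric adapted to an operator

**Lemma 1.** *Let $H$ be hyperbolic and let $a\in\mathbb C[H]$ satisfy $\|\lambda(a)\|<1$. There are a finite symmetric generating set $S$ and constants $C$ and $0<\theta<|S|^{-1/2}$ such that*
$$|a^k(g)|\le C\theta^{|g|_S}\qquad(k\ge0,\ g\in H).$$

*Proof.* Start with a word metric whose generators include $\operatorname{supp}a$. Let $T$ be the operator on $\ell^2H$ with matrix $T(x,y)=a(x^{-1}y)$, and fix $\rho$ with $\|T\|<\rho<1$. Put
$$R_\zeta=(1-\zeta T)^{-1},\qquad f(g)=\sup_{|\zeta|=1}|R_\zeta(1,g)|.$$
Then $|a^k(g)|\le f(g)\le\sum_j|a^j(g)|\le\rho^{|g|}/(1-\rho)$. Interpolating between $\|a^j\|_2\le\rho^j$ and $\|a^j\|_1\le\|a\|_1^j$ shows that $f\in\ell^p$ for some $p<2$.

For a sufficiently large constant $M$, define
$$\Phi(g)=\sup_{u,v\in H}e^{-M(|u|+|v|)}f(ugv),\qquad\psi=-\log\Phi.$$
Then $f\le\Phi\in\ell^p$ and $e^{-M|g|}\le\Phi(g)\le\rho^{|g|}/(1-\rho)$. Multiplying $g$ by a generator on either side changes $\psi(g)$ by at most $M$.

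We claim that if $g=g_1g_2$ and $|g|=|g_1|+|g_2|$, then
$$\psi(g)\ge\psi(g_1)+\psi(g_2)-O(\log(2+|g|)).\tag{1}$$
Let $P$ be the projection onto $\ell^2B(g_1,r)$. Put $Q=1-P$, $A=1-\zeta T$ and $R^Q=\sum_{j\ge0}\zeta^j(QTQ)^jQ$. Block inversion gives
$$R_\zeta=R^Q+R_\zeta P(A-AR^QA)PR_\zeta .$$
The norm of $A-AR^QA$ is bounded in terms of $\rho$. Only paths avoiding $B(g_1,r)$ contribute to $R^Q(1,g)$. By (F1),
$$f(g)\le\frac{\rho^{\,2^{(r-1)/\delta}}}{1-\rho}+O(1)\,|B(r)|\,e^{2Mr}\Phi(g_1)\Phi(g_2).$$
Take $r$ to be a large constant times $\log(2+|g|)$. The first term is then at most $e^{-M|g|}\le\Phi(g_1)\Phi(g_2)$, so
$$f(g)\le(2+|g|)^{O(1)}\Phi(g_1)\Phi(g_2).\tag{2}$$

To replace $f$ by $\Phi$, consider $u,v$ in the supremum defining $\Phi(g)$. Terms with $|u|+|v|>|g|$ are $O(e^{-M|g|})$ and are harmless. For the others, use the thin quadrilateral with vertices $u^{-1},1,g,gv$.

Suppose first that $g_1$ is boundedly close to the side $[u^{-1},gv]$. Then (2), applied to $ugv$, gives
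$$f(ugv)\le(2+|g|)^{O(1)}\Phi(ug_1)\Phi(g_2v)\le(2+|g|)^{O(1)}e^{M(|u|+|v|)}\Phi(g_1)\Phi(g_2).$$
If instead $g_1$ is boundedly close to $[u^{-1},1]$, then $|u|\ge|ug_1|+|g_1|-O(1)$. Hence
$$e^{-M(|u|+|v|)}f(ug_1g_2v)\le O(1)e^{-M|g_1|}\Phi(g_2)\le O(1)\Phi(g_1)\Phi(g_2).$$
The side $[g,gv]$ is symmetric. This proves (1).

For large $t$, let $S$ be the symmetrization of $\{g:\psi(g)\le t\}$. It generates $H$, has size $O(e^{pt})$, and its elements have length $O(t)$. Cut a geodesic word for $g$ into $g_1\cdots g_n$, each time taking the longest prefix of the remainder with $\psi\le t$. Then $n\ge|g|_S$ and $\psi(g_i)>t-M$ for $i<n$.

Join the pieces in pairs, then pairs of pairs, and so on. The total loss in (1) is
$$O\Big(\sum_{j\ge1}n2^{-j}\log(2^jt)\Big)=O(n\log t).$$
Thus $\Phi(g)\le C\theta^{|g|_S}$ with $\theta=e^{-t+O(\log t)}$. Since $p<2$, we have $\theta^2|S|<1$ for large $t$. ∎

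## 4. Quotients by randomly labelled complete graphs

Let $G$ be a nonelementary hyperbolic group with a finite aspherical presentation complex $X$. In particular, $G$ is torsion-free. Fix a finite symmetric generating set $S$, with growth rate $q$. After Tietze moves, we may assume that the elements of $S$ are oriented edges of $X$. Choose a geodesic $S$-word for each element of $G$. Fix
$$0<\alpha<\tfrac12,\qquad\tau=(1-2\alpha)/6.$$

For each large $L$, let $\Theta$ be a finite graph with oriented edges and random edge labels in $G$, satisfying:

- **(H1)** $\Theta$ has at most $q^{(1-2\alpha)L+o(L)}$ components. Each is a complete graph with at most $q^{\alpha L+o(L)}$ vertices.
- **(H2)** Every label has length $L+O(1)$.
- **(H3)** For each fixed $k$, any $k$ distinct edges take any prescribed labels with probability $O(q^{-kL})$.

Let $w_e$ be the chosen word for the label of $e$. The reversed edge reads $w_e^{-1}$. Let $N$ be normally generated by the labels of closed paths, and put $G'=G/N$.

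In each component choose a base vertex and fill in the triangles containing it. The filled component is contractible. Attaching these triangles to $X$ along their labels gives a presentation complex $Y$ for $G'$.

Below, implicit constants may depend on any fixed parameters, but not on $L$. "A.a.s." means with probability tending to one as $L\to\infty$. Distances in $G$ and $G'$ refer to $S$.

**Theorem 2.** *For every $\varepsilon>0$, a.a.s.:*

- **(a)** *$G'$ is hyperbolic, and $N$ has no nontrivial element of length less than $\tau L$.*
- **(b)** *$Y$ is aspherical.*
- **(c)** *There are probability measures $\mu_x$ on $G'$, supported in $B(x,\tau L/4)$, with $\|\mu_x-\mu_{xs}\|_1\le\varepsilon$ for all $x\in G'$ and $s\in S$.*

### 4.1. The probabilistic estimate

For a geodesic word $w$, let $w(t)\in G$ be its prefix of length $t$. Intervals $[i,i+l]$ of $w$ and $[i',i'+l]$ of $w'$ *match via* $c\in G$ if one of the following holds for all $0\le t\le l$:
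$$d\big(w(i+t),c\,w'(i'+t)\big)\le\log L,\quad\text{or}\quad d\big(w(i+t),c\,w'(i'+l-t)\big)\le\log L.$$

Let $u$ be one of our chosen geodesic words, possibly empty. Let $\mathbf e=(e_1,\dots,e_k)$ be a sequence of distinct edges. An interval of $w_{e_j}$ is *predictable* if it matches

- an interval of $u$ or of an earlier word $w_{e_h}$, $h<j$; or
- via some $c\ne1$, an interval of $w_{e_j}$ that starts no later.

Let $p_j$ be the largest total length of at most $\log L$ nonoverlapping predictable intervals of $w_{e_j}$. If $\mathbf e$ meets $n_0$ vertices and $n_1$ components, define its cost and excess by
$$\operatorname{cost}(\mathbf e)=\big(\alpha n_0+(1-2\alpha)n_1\big)L,\qquad \operatorname{ex}(u,\mathbf e)=\sum_jp_j-\operatorname{cost}(\mathbf e).$$

**Lemma 3.** *Fix $K$. A.a.s., $\operatorname{ex}(u,\mathbf e)\le|u|+\tau L/4$ whenever $|u|\le KL$ and $\mathbf e$ has at most $K$ edges.*

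*Proof.* We claim that, given $u$ and the earlier labels, at most $q^{L-p+o(L)}$ labels of $e_j$ have $p_j=p$.

There are $q^{o(L)}$ ways to specify the positions of the intervals and their partners, and the directions of the matches. Fix these, write $w=w_{e_j}$, and choose the points $w(t)$ at the ends of the intervals from left to right. A gap of length $l$ gives $O(q^l)$ choices. It suffices to show that a predictable interval gives $\exp O(\sqrt L\log L)$ choices. We use two observations.

*Copying.* Once $w(t)$ is chosen, each earlier point of $w$ has $O(1)$ possibilities, since geodesics with the same ends fellow-travel. So an interval matching part of an earlier word, or an interval wholly to its left, gives $L^{O(1)}$ choices.

*Conjugating.* Suppose some $c\ne1$ moves both ends $x,y$ of an interval by at most $2\sqrt L$. Then $x^{-1}y$ conjugates $x^{-1}cx$ to $y^{-1}cy$, and both of these lie in $B(2\sqrt L)$. By (F2), there are $q^{O(\sqrt L)}$ choices.

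It remains to treat an interval $[i,i+l]$ with partner $[i',i'+l]$ in $w$, where $i'\le i<i'+l$.

- If the directions agree and $i-i'\le\sqrt L$, use the second observation.
- If they agree and $i-i'>\sqrt L$, cut into $O(\sqrt L)$ pieces of length at most $\sqrt L$ and use the first.
- If they are opposite, $c$ exchanges $w(i)$ and $w(i'+l)$ up to distance $\log L$. Apply the second observation to $[i,i'+l]$ with $c^2\ne1$. The remainder $[i'+l,i+l]$ copies $[i',i]$.

This proves the claim. By (H3), given $u$ and $\mathbf e$, prescribed values $(p_j)$ have probability at most $q^{-\sum p_j+o(L)}$. By (H1), there are at most $q^{\operatorname{cost}+o(L)}$ sequences with given $n_0,n_1$. There are $O(q^{|u|})$ chosen words of each length. A union bound gives failure probability at most $q^{-\tau L/4+o(L)}$. ∎

The rest of this section is deterministic. It uses Lemma 3 for finitely many values of $K$, all independent of $L$.

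### 4.2. Diagrams

A *diagram* is a map to $X$ from a sphere with holes. Its oriented boundary circles read the labels of closed paths $\gamma_1,\dots,\gamma_r$ in $\Theta$, except possibly for one *outer* circle reading a word $y$. Its *complexity* is $\sum|\gamma_i|$, counting edges of $\Theta$.

Capping the $\gamma_i$ in the filled components gives a disc in $Y$ with boundary $y$, or a sphere in $Y$. This is well defined up to homotopy. By transversality, every null word of $G'$ and every homotopy class of spheres has a diagram. Let $n(y)$ be the least complexity of a diagram with outer word $y$. It depends only on the value of $y$ in $G$.

**Lemma 4.** *Fix $K$ and let $L$ be large. Consider either of the following classes:*

- **(D)** *diagrams of least complexity with a given outer word, which is a concatenation of at most $K$ geodesic words;*
- **(S)** *diagrams of least complexity among those giving homotopically nontrivial spheres. In this case assume Theorem 2(a).*

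*If this complexity is at most $K$, the class contains a diagram with these properties.*

1. *Each $\gamma_i$ is a simple cycle.*
2. *Cutting along at most $2r$ arcs, labelled by geodesic words of length $O(1)$, gives a disc. Its boundary lifts to a polygon in the Cayley graph of $G$ with $O(1)$ geodesic sides.*
3. *All but $O(1)$ of the original boundary is covered by $O(1)$ nonoverlapping segments, grouped in pairs called* bands. *The two segments of a band have equal length and fellow-travel in the polygon, within $O(1)$ and in opposite directions.*
4. *If both segments of a band lie on occurrences of the same edge of $\Theta$, they match via some $c\ne1$.*

*Proof.* (1) Split a hole whose path repeats a vertex into two holes. Fill within $X$ any hole whose path has length at most two. These operations neither increase complexity nor change the homotopy class.

(2) A *cut system* is an embedded graph that joins all boundary circles and becomes a tree when each circle is collapsed to a point. Its arcs are mapped to $S$-words. After deleting dangling arcs and suppressing interior vertices of degree two, it has at most $2r$ arcs.

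Choose a diagram in the class satisfying (1), and a cut system, of least total cut length. The arc labels are geodesic. The cut polygon has $O(1)$ geodesic sides, so every vertex is within some $\Delta=O(1)$ of another side.

Consider an arc with label $g$. The polygon reads $AgBg^{-1}$, where $A$ and $B$ run around the two parts of the tree separated by the arc. Let $x_i,x_i'$ be the two copies of position $i$ on the arc, and suppose $\Delta<i<|g|-\Delta$.

The point $x_i$ is not within $\Delta$ of $A$. Otherwise we could draw a short arc across the polygon to $A$ and delete the first $i$ letters of $g$, shortening the cut system. The same applies to $B$. So $d(x_i,x_j')\le\Delta$ for some $j$.

We also have $|i-j|\le\Delta$, since otherwise the short arc from $x_i$ to $x_j'$ could replace the part of $g$ between positions $i$ and $j$. Hence $d(x_i,x_i')\le2\Delta$. An arc across the polygon from $x_i$ to $x_i'$ gives a simple closed curve $c_i$ in the diagram, representing an element of $B(2\Delta)$. We can choose these curves disjoint.

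In case (D), these elements are distinct for distinct $i$. If two were equal, removing the annulus between the curves would shorten the cut system and preserve the boundary words. Thus $|g|\le2\Delta+|B(2\Delta)|+1$.

In case (S), $c_i$ represents an element of $N$, so it is null-homotopic in $X$ by Theorem 2(a). It splits the sphere into two diagrams of smaller complexity, one of them homotopically nontrivial. This is impossible, so $|g|\le2\Delta+1$.

(3) Triangulate the polygon by geodesic diagonals. Each triangle pairs its sides through its tripod, reversing boundary orientation. Composing these pairings across the diagonals gives $O(1)$ bands with $O(1)$ error. Discard the portions involving cut arcs. Also discard bands shorter than a sufficiently large constant.

(4) Suppose both segments lie on the same translate of $w_e$. Being long, they share a vertex and traverse $e$ in opposite directions. By (1), they belong to different holes. Merge these holes along an arc with trivial label joining the two copies of the shared vertex. The two occurrences of $e$ cancel. This reduces complexity by two and preserves the outer word or homotopy class, a contradiction. ∎

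### 4.3. Diagrams increase the excess

Take a diagram from Lemma 4. Write its outer word as $vu^{-1}$, where $u$ is a chosen geodesic word and is one of the geodesic pieces. We allow $u$ to be empty; for a sphere, both words are empty.

Let $\mathbf e$ be a sequence of edges with vertex set $V$. Assume it is *full*: it contains every edge with both ends in $V$. Classify the boundary as follows:

- *old:* $u$ and the occurrences of edges of $\mathbf e$;
- *new:* the occurrences of all other edges;
- *free:* $v$.

Let $\ell_{\rm old},\ell_{\rm new},\ell_{\rm free}$ be the total lengths of the bands joining a new segment to an old, new or free segment, respectively.

Let $\nu$ count the vertices of the cycles $\gamma_i$ outside $V$, with multiplicity. Let $\chi$ count the *excursions*: subpaths of the cycles with endpoints in $V$ and with a nonempty set of interior vertices, all outside $V$.

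**Lemma 5.** *If $\nu\ge1$, one can append some edges of the diagram to $\mathbf e$ to obtain $\mathbf e'$ with*
$$\operatorname{ex}(u,\mathbf e')\ge\operatorname{ex}(u,\mathbf e)+\tau L+\frac{\chi L+\ell_{\rm old}-\ell_{\rm free}}{2\nu}-O(1).$$

*Proof.* There are $\nu+\chi$ new edge occurrences, so
$$(\nu+\chi)L=\ell_{\rm old}+2\ell_{\rm new}+\ell_{\rm free}+O(1).$$
Append the distinct new edges in order of nonincreasing multiplicity $m_j$. Let $\mathbf e_t$ consist of $\mathbf e$ and the new edges of multiplicity at least $t$. Note that $m_j\le\nu$.

Assign each new–old band to its new segment. Assign each new–new band to the segment on the later edge. If the edges are equal, assign it to the segment that starts later in $w_e$, breaking ties arbitrarily. By Lemma 4, the assigned segments are predictable. Those on any one occurrence of $e_j$ therefore have total length at most $p_j$. Summing over new edges gives
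$$\sum_jm_jp_j\ge\ell_{\rm old}+\ell_{\rm new}=\tfrac12\big((\nu+\chi)L+\ell_{\rm old}-\ell_{\rm free}\big)-O(1).$$

A vertex outside $V$ belongs to $\mathbf e_t$ only if at least $t$ cycles pass through it. A component disjoint from $V$ meets $\mathbf e_t$ only if it contains at least $t$ cycles, each with at least three vertices. Hence
$$\sum_{t=1}^{\nu}\big(\operatorname{cost}(\mathbf e_t)-\operatorname{cost}(\mathbf e)\big)\le\Big(\alpha+\frac{1-2\alpha}{3}\Big)\nu L=\big(\tfrac12-\tau\big)\nu L.$$
Subtract the two estimates and average over $t$. Some $\mathbf e_t$ has the required excess. ∎

Apply this with $u$ and $\mathbf e$ empty, so that $\nu=n(y)$ and $\ell_{\rm free}\le|y|$. By Lemma 3, for each fixed $K$ and large $L$,
$$n(y)\le\frac{|y|}{\tau L}\tag{3}$$
whenever $n(y)\le K$ and $y$ is a concatenation of at most $K$ geodesic words.

### 4.4. Proof of Theorem 2(a)

Present $G'$ with generators $B_G(2L)$. The relators are all words of length at most three that are trivial in $G$, together with the triangles of $\Theta$.

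For large $L$, the first family gives a linear isoperimetric inequality for $G$ with an absolute constant. Indeed, the word metric is $\lceil d/2L\rceil$, so its hyperbolicity constant is absolute. By (F1), it suffices to fill loops of absolutely bounded length. Subdivide such a loop into steps of $S$-length at most $L$, and join its vertices to a base point by geodesics. Consecutive geodesics fellow-travel within $L+O(1)$. Marking them at spacing $\lfloor L/2\rfloor$ gives a filling by boundedly many triangles with sides at most $2L$.

Now fix $K$, and let $y$ be a null word with $l$ letters and area at most $K$. If $l\ge K$, its area is at most $l$. Otherwise $n(y)\le3K$, and (3) gives $n(y)\le2l/\tau$.

The polygon of Lemma 4 has at most $l+n(y)+8r\le l+4n(y)$ sides, each of $S$-length at most $2L$. Fill it over $G$ and reglue the cuts. Each of the at most $4r$ subdivisions of a letter costs one triangle, and each $\gamma_i$ is filled by $|\gamma_i|-2$ triangles. Thus
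$$\operatorname{Area}(y)\le Cl,$$
where $C$ depends only on $\alpha$, and in particular not on $K$.

We can therefore apply (F3). Rescaling, triangles in the $S$-metric on $G'$ are $O(L)$-slim, and every null $S$-word satisfies
$$n(y)\le3C'\lceil|y|/2L\rceil.\tag{4}$$
If $g\in N$ and $|g|<\tau L$, then (4) bounds $n(g)$, and (3) gives $n(g)=0$. So $g=1$. ∎

### 4.5. Proof of Theorem 2(b)

For each fixed $K$, every spherical diagram of complexity at most $K$ is null-homotopic. Otherwise Lemma 4(S) applies, with positive complexity because $X$ is aspherical. Lemma 5 then gives excess at least $\tau L-O(1)$ with $u$ empty, contradicting Lemma 3.

Now take any sphere in $Y$, represented by a diagram with triangular holes. Triangulate it so that vertices map to the base point, edges map to $S$-words of length at most $4L$, and each triangle has complexity at most three. Lift to the universal cover. The vertices define a simplicial map to a Rips complex of $G'$, which is contractible for a parameter of size $O(L)$. Extend this map over a triangulated 3-ball.

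Map the additional edges to geodesics of length $O(L)$. By (4), the additional triangles can be filled with uniformly bounded complexity. The boundary of each tetrahedron then has uniformly bounded complexity, so it is null-homotopic. The original sphere therefore extends over the ball. Thus $\pi_2(Y)=0$, and the 2-complex $Y$ is aspherical. ∎

In particular, $G'$ is torsion-free and nontrivial, hence infinite.

### 4.6. Proof of Theorem 2(c)

**Lemma 6.** *Fix $R$. A.a.s., every $o\in G'$ with $|o|\le RL$ has at most $L^{O(1)}$ preimages in $G$ of length at most $|o|+\tau L/2$.*

*Proof.* Let $u$ be the chosen word for a shortest preimage, and let $v$ range over the chosen words for the preimages to be counted. By (4), $n(vu^{-1})$ is bounded. Choose a diagram from Lemma 4 for each $v$. It lifts to the $G'$-cover of $X$, with $v$ running from $1$ to $o$.

For any full sequence $\mathbf e$, we claim that
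$$\ell_{\rm free}\le\ell_{\rm old}+\chi L+\tau L/2+O(1).\tag{5}$$
Consider increments of the function $|\cdot|_{G'}$ along the oriented boundary. On the two segments of a band they cancel up to $O(1)$. Around a cycle they sum to zero. Along an excursion their sum has absolute value at most $L+O(1)$, since its endpoints coincide or are joined by an edge of $\Theta$.

Summing over the new boundary shows that the free segments of new–free bands have total increment at most $\ell_{\rm old}+\chi L+O(1)$. That increment is also at least
$$|o|-(|v|-\ell_{\rm free})\ge\ell_{\rm free}-\tau L/2.$$
This proves (5).

Start with $\mathbf e$ empty. If one of the diagrams uses a vertex outside $\mathbf e$, then Lemma 5 and (5) extend $\mathbf e$ by boundedly many vertices, increasing $\operatorname{ex}(u,\mathbf e)$ by at least $\tau L/2$. Make the sequence full again; this costs nothing and cannot decrease the excess.

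Repeat. Lemma 3 rules out more than $2(R+1)/\tau$ repetitions. We obtain one bounded sequence $\mathbf e$ containing all edges of all the chosen diagrams.

A band joining $v$ to itself has length $O(1)$. To see this, let $v'$ be the subword from the start of its first segment to the end of its second. The image of $v'$ in $G'$ has length $O(1)$. Since $|v|\le|o|+\tau L/2$, we get $|v'|\le\tau L/2+O(1)$. By part (a), $v'$ equals an element of bounded length already in $G$. As $v$ is geodesic, $|v'|=O(1)$.

Consequently each $v$ is a product in $G$ of $O(1)$ factors. Each factor has bounded length, or is a subword of $u^{\pm1}$ or of $w_e^{\pm1}$ for some $e\in\mathbf e$. There are $L^{O(1)}$ such products. ∎

We now use a standard averaging device; compare [BO, §5.3]. Given $E:G'\to G'$ and $m\ge1$, put $E_k(x)=E(B(x,k))$. Let $\mu_x^E$ be the average of the uniform measures on $E_k(x)$ for $1\le k\le m$.

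If $x,y$ are adjacent, both $E_k(x)$ and $E_k(y)$ lie between $E_{k-1}(x)$ and $E_{k+1}(x)$. Their uniform measures therefore differ by at most $2\log(|E_{k+1}(x)|/|E_{k-1}(x)|)$. Telescoping gives
$$\|\mu_x^E-\mu_y^E\|_1\le\frac4m\log|E_{m+1}(x)|.\tag{6}$$
We apply this at two scales.

*Large scale.* Take $m=RL$, with $R$ a large fixed integer. Choose a geodesic ray from each $y$ to one fixed boundary point, and let $E(y)$ be its vertex at distance $3m$. By slimness, $E_{m+1}(x)$ lies within $C_1L$ of the ray from $x$, with $C_1$ independent of $R$. It also lies in $B(x,5RL)$. Hence (6) is at most $C_2/R$ for large $L$, with $C_2$ independent of $R$. Fix $R$ so that this is at most $\varepsilon/2$, and call these measures $\eta_x$.

*Small scale.* Take $m=\lfloor\tau L/20\rfloor$ and $o\in G'$. Let $E(y)$ be the vertex at distance $3m$ along a chosen geodesic from $y$ to $o$, or $o$ if that geodesic is shorter. Call the resulting measures $\mu_x^o$. They are supported in $B(x,\tau L/4)$.

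If $d(x,o)\le5RL$, then $|E_{m+1}(x)|\le L^{O(1)}$. Indeed, translate so that $x=1$. For $y\in B(m+1)$, lift the geodesics $[1,y]$ and $[y,o]$ consecutively to $G$. Their endpoint $g$ has length at most $|o|+2m+2$, so Lemma 6 gives $L^{O(1)}$ possibilities for $g$. The lift of $E(y)$ is either $g$ or is at distance at least $2m-1$ from the first side. By hyperbolicity of $G$, it lies within $O(1)$ of $[1,g]$, which proves the bound.

By (6), $\|\mu_x^o-\mu_y^o\|_1=O(\log L/L)$ for such $x,o$ and every neighbour $y$ of $x$. The measures
$$\mu_x=\sum_o\eta_x(o)\,\mu_x^o$$
now satisfy (c). ∎

## 5. Forcing one norm inequality

Let $Z=\{1,z\}$ have order two. Call $(G,\widetilde G)$ *admissible* if $G$ is as in (F4) and $\widetilde G$ is a central extension of $G$ by $Z$.

**Proposition 7.** *Let $(G,\widetilde G)$ be admissible. Let $a=a^*\in\mathbb R[\widetilde G]$ have coefficient sum zero and $\|\lambda(a)\|<1$. Let $F\subset G$ be finite and $\varepsilon>0$. There are an admissible pair $(G',\widetilde G')$ and a surjection $\widetilde G\to\widetilde G'$ taking $z$ to $z$ such that:*

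1. *$G\to G'$ is injective on $F$;*
2. *$\|a\|_{C^*(\widetilde G')}<1$;*
3. *whenever $G$ has an $(R,\varepsilon')$-witness, $G'$ has an $(R,\varepsilon'+\varepsilon)$-witness.*

*Proof.* Apply Lemma 1 to $\widetilde G$, and let $S$ be the image of the resulting generating set in $G$, with $1$ removed. Measure elements of $\widetilde G$ by the $S$-lengths of their images. Then $|a^k(g)|\le C\theta^{|g|}$ and $\theta^2q<1$. Choose $0<\alpha<1/2$ with
$$\theta q^{1-\alpha}<1.$$

**Reduction to signed sums.** Let $m\ge1$ bound the lengths in $\operatorname{supp}a$. Let $f_k$ be the restriction of $a^k$ to $\{|g|\le L\}$, and put $b_k=f_ka-f_{k+1}$. Then $b_k$ is supported on
$$\mathcal A=\{g\in\widetilde G:L-m<|g|\le L+m\},$$
and $\|b_k\|_\infty\le C_1\theta^L$. With $J=L^2$, telescoping gives
$$a^J=f_J+\sum_{k<J}b_ka^{J-1-k},\qquad \|f_J\|_1\le O(q^{L/2})\|\lambda(a)\|^J=o(1).\tag{7}$$
Use binary expansions to write
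$$b_k=C_1\theta^L\sum_{i\ge1}2^{-i}\beta_{k,i},\qquad\beta_{k,i}:\mathcal A\to\{\pm1\}.$$
The terms with $i>J$ have total $\ell^1$-norm $o(1)$, even after summing over $k<J$. We will control the $O(L^4)$ elements
$$x=\pm(s-1)\beta_{k,i}\qquad(s\in\operatorname{supp}a,\ k<J,\ i\le J).\tag{8}$$

**The graph.** Let $p=\lceil q^{\alpha L/2}\rceil$ and $D=p^2$. Give the vertices of a complete graph on $D$ vertices signs $\epsilon_i$ with sum $p$. Since $(\sum\epsilon_i)^2=D$, exactly half its edges have $\epsilon_i\epsilon_j=-1$. Orient each edge by $i<j$.

Each $x$ in (8) has the form
$$x=\sum_{g\in I_+}g-\sum_{g\in I_-}g,$$
where $I_\pm$ are lists of $|\mathcal A|$ elements. Append the same set of at most $D^2$ elements of $\mathcal A$ to both lists, so that their length is divisible by $D(D-1)/4$.

Take just enough copies of the signed complete graph to hold these lists. Assign $I_+$ to the edges with $\epsilon_i\epsilon_j=-1$, and $I_-$ to the other edges, by independent uniformly random bijections. Do this independently for every $x$, and let $\Theta$ be the disjoint union.

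There are $O(L^4q^L/D^2)$ components. Each list has size comparable to $q^L$ and contains each element of $G$ only $O(1)$ times. So the projected labels satisfy (H1)–(H3). For large $L$, choose a labelling satisfying Theorem 2. Then $G'$ is as in (F4), and conclusion 1 holds.

**The central extension.** Let $\widetilde G'$ be the quotient of $\widetilde G$ in which the labels multiply to $1$ around each filled triangle. We must check that $z$ survives.

Choose lifts to $\widetilde G$ of the generators of $X$, and let $\mathcal F$ be the free group on these generators. Then $\widetilde G'$ is obtained from $\mathcal F\times Z$ by setting each relator of $Y$ equal to a specified element of $Z$. Let $\mathcal R=\ker(\mathcal F\to G')$. Asphericity implies that $\mathcal R/[\mathcal F,\mathcal R]$ is free abelian on the relators. The specified values therefore extend to a conjugation-invariant homomorphism $\mathcal R\to Z$. Its graph is the kernel of $\mathcal F\times Z\to\widetilde G'$ and meets $Z$ trivially. Thus $(G',\widetilde G')$ is admissible.

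**The norm bound.** In $\widetilde G'$, the labels of each component have the form $g_{ij}=h_i^{-1}h_j$. In $C^*(\widetilde G')$ we therefore have
$$0\le\Big(\sum_i\epsilon_ih_i\Big)^*\Big(\sum_j\epsilon_jh_j\Big)=D+\sum_{i<j}\epsilon_i\epsilon_j(g_{ij}+g_{ij}^{-1}).$$
Summing over the components belonging to $x$ gives $x+x^*\le O(q^L/D)$. Both signs occur in (8), so every state $\omega$ satisfies
$$|\operatorname{Re}\omega(x)|=O(q^{(1-\alpha)L}).\tag{9}$$

Suppose $\|a\|_{C^*(\widetilde G')}\ge1$. Choose a spectral value $t$ of $a$ with $|t|\ge1$, and a state $\omega$ extending evaluation at $t$ on $C^*(1,a)$. Then $\omega(ya)=t\,\omega(y)$ for all $y$. Multiply (7) on the left by $a$ and apply $\omega$. This gives
$$1\le o(1)+\sum_{k<J}|\operatorname{Re}\omega(ab_k)|.$$
The coefficient sum of $a$ is zero, so $a=\sum_sa(s)(s-1)$. By (9), the right side is at most
$$o(1)+O\big(L^2(\theta q^{1-\alpha})^L\big)=o(1).$$
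This contradiction proves conclusion 2.

**Transfer of witnesses.** Let $\xi$ be an $(R,\varepsilon')$-witness for $G$, and let $\pi:G\to G'$ be the quotient map. Use Theorem 2(c) with a tolerance small enough that $\|\mu_x-\mu_{xs}\|_1\le\varepsilon$ for $s\in S_0$. By Theorem 2(a), each $x\in G'$ with $|x|\le\tau L/3$ has a unique preimage $\widehat x$ of length at most $\tau L/3$. Define
$$\xi'_x=\sum_{y\in G'}\mu_x(y)\;y\cdot\pi_*\xi_{\widehat{y^{-1}x}}.$$
This measure is supported in the $S_0$-ball of radius $R$ about $x$. For $y\in\operatorname{supp}\mu_x$, $s\in S_0$ and large $L$, we have $\widehat{y^{-1}xs}=\widehat{y^{-1}x}\,s$. Hence $\|\xi'_x-\xi'_{xs}\|_1\le\varepsilon'+\varepsilon$. ∎

A similar transfer of witnesses through local sections is used in [ZD, §4].

## 6. Proof of Theorem A

Take $G_1$ from (F4), and put $\widetilde G_1=G_1\times Z$. List the following countably many tasks so that each appears infinitely often:

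- type I: an element of $\mathbb Q[\widetilde G_1]$ with coefficient sum zero;
- type II: an element of $\mathbb Q[G_1]$ with coefficient sum zero.

Suppose $(G_n,\widetilde G_n)$ has been constructed, and let $x$ be the $n$-th task. Define $y_n\in\mathbb R[\widetilde G_n]$ as follows.

For type I, let $y_n$ be the image of $x$. For type II, if the image of $x$ in $\mathbb R[G_n]$ has zero coefficient at $1$, use (F2) to choose a convex combination $y_n$ of its conjugates with reduced norm less than $1/n$. Here we identify $\mathbb R[G_n]$ with $\frac{1+z}{2}\mathbb R[\widetilde G_n]$. In the remaining case put $y_n=0$.

Let $r_n=\|\lambda_{\widetilde G_n}(y_n)\|$. Choose a finitely supported unit vector $\zeta_n$ with $\|y_n\zeta_n\|_2\ge r_n-1/n$. Choose a finite set $F_n\subset G_n$ with at least $n$ elements, containing the image of $F_{n-1}$ and the projections of the supports of $\zeta_n$ and $y_n\zeta_n$.

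Apply Proposition 7 with
$$a=\frac{y_n^*y_n}{(r_n+1/n)^2},\qquad F=F_n,\qquad\varepsilon=2^{-n},$$
to obtain $(G_{n+1},\widetilde G_{n+1})$.

Let $\Gamma$ and $\widetilde\Gamma$ be the direct limits. The group $\Gamma$ is finitely generated, infinite and torsion-free, and has property (T). The group $\widetilde\Gamma$ is a central extension of $\Gamma$ by $Z$. Let $\sigma$ be a $\{\pm1\}$-valued cocycle representing it. By construction,
$$r_n-1/n\le\|\lambda_{\widetilde\Gamma}(y_n)\|\le\|y_n\|_{C^*(\widetilde\Gamma)}\le r_n+1/n.\tag{10}$$

**The full algebras.** By the type I tasks and (10), the full and reduced norms agree on rational elements of the group ring of $\widetilde\Gamma$ with coefficient sum zero. By continuity they agree on the real ones. Taking real and imaginary parts gives $\|x\|_{C^*(\widetilde\Gamma)}\le2\|\lambda(x)\|$ for the complex ones.

Thus $\lambda$ is injective on the kernel of the trivial character, so $1\oplus\lambda$ is faithful. Since $\widetilde\Gamma$ is nonamenable, the trivial character does not factor through $\lambda$. Therefore
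$$C^*(\widetilde\Gamma)\cong\mathbb C\oplus C^*_r(\widetilde\Gamma).$$
Cutting by the central projections $(1+z)/2$ and $(1-z)/2$ gives statements 1 and 2.

**Exactness.** Fix $n$. The hyperbolic group $G_n$ has an $(R,2^{-n})$-witness for some $R$. By Proposition 7, every $G_m$ with $m\ge n$ has an $(R,3\cdot2^{-n})$-witness $\xi^m$.

For each $x\in\Gamma$, choose a preimage $\widehat x\in G_1$. Push $\xi^m_{\widehat x}$ forward to $\Gamma$ and take the limit along a fixed free ultrafilter. These measures are supported in the finite set $B(x,R)$. Also, $\widehat{xs}=\widehat x\,s$ in $G_m$ for all large $m$. The limits thus form an $(R,3\cdot2^{-n})$-witness. By (F5), $\Gamma$ is exact.

**Simplicity.** Let $W$ be the space of elements of $\mathbb R[\Gamma]$ with zero coefficient at $1$. By the type II tasks and (10), each element of $W$ with coefficient sum zero has convex combinations of conjugates of arbitrarily small reduced norm.

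Nonamenability makes the coefficient sum an unbounded functional on $W$ for the reduced norm. Its kernel is therefore dense, and the averaging property holds throughout $W$. Averaging real and imaginary parts successively extends it to all trace-zero elements of $C^*_r(\Gamma)$.

Consequently the closed ideal generated by a nonzero positive element contains its trace times the identity. So $C^*_r(\Gamma)$ is simple. Bryder and Kennedy [BK] proved that every reduced twisted group algebra of a C\*-simple group is simple. This gives statement 3. ∎
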